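# Time-periodic solutions of the Einstein–scalar field equations near anti-de Sitter space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spherically symmetric Einstein equations with a negative cosmological constant, a real massless scalar field and reflecting boundary conditions have smooth, non-static, time-periodic solutions arbitrarily close to anti-de Sitter space. Such solutions were predicted by Maliborski and Rostworowski. They bifurcate from every linear mode in dimension $3+1$, and from the fundamental mode in every higher dimension. Their frequencies fill a set of asymptotically full measure.

## 1. Introduction

In dimension $d+1$, $d\ge3$, consider
$$\mathrm{Ric}(\mathbf g)+d\,\mathbf g=(d-1)\,\mathrm d\phi\otimes \mathrm d\phi,\qquad \Box_{\mathbf g}\phi=0,\tag{1.1}$$
$$\mathbf g=\cos^{-2}x\,\big(-Ae^{-2\delta}dt^2+A^{-1}dx^2+\sin^2x\;\mathbf g_{S^{d-1}}\big),\qquad 0\le x<\pi/2 .$$
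Here $\phi,A,\delta$ are real functions of $(t,x)$. At $x=\pi/2$ we impose the reflecting conditions $\phi=O(\cos^dx)$, $A=1$, $\delta=0$.

Anti-de Sitter space (AdS) is the solution $\phi=\delta=0$, $A=1$. Its linear modes are $e_p(x)\cos pt$, where $p\in\Sigma=\{d,d+2,\dots\}$ and $\int e_p^2\tan^{d-1}x\,dx=1$. The problem is therefore completely resonant.

Bizoń and Rostworowski [3] found numerically that arbitrarily small perturbations of AdS can collapse. Maliborski and Rostworowski [11] then gave formal and numerical evidence that single modes continue to time-periodic solutions. Proving that these solutions exist has remained open; see [5] for a recent account. The best rigorous results known to us are the following.

- For semilinear models on a fixed background, periodic solutions were constructed by Chatzikaleas and Smulevici [4] and by Berti, Langella and Silimbani [2], for frequency sets of measure zero. Silimbani [12] reached asymptotically full measure for the cubic wave equation on $S^3$.
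- For (1.1) itself, Craps, Evnin and Vanhoof [7] found a selection rule for the resonant interactions. Chatzikaleas and Smulevici [5] obtained formulas and asymptotics for the mode couplings when $d=3$.
- Chruściel [6] constructed periodic solutions of Einstein's equations driven by time-periodic data at infinity. They do not satisfy reflecting conditions.

**Theorem.** *Suppose that $d=3$ and $p\in\Sigma$ is arbitrary, or that $d\ge4$ and $p=d$. There are $\tau>0$ and a set $\mathcal C\subset(0,1)$, with*
$$|(0,\lambda)\setminus\mathcal C|=O(\lambda^{9/8})\quad\text{as }\lambda\to0,$$
*such that for each $\lambda\in\mathcal C$ the system (1.1) has a solution of minimal period $2\pi/\omega$, where $\omega=p(1-\tau\lambda)$. The solution is $C^\infty$, including at the centre, and $A,\delta,\phi/\cos^dx$ are $C^\infty$ up to $x=\pi/2$. It satisfies the reflecting conditions, has mass $\lambda+O(\lambda^2)$, and*
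$$\phi=p^{-1}\sqrt\lambda\,e_p(x)\cos\omega t+O(\lambda^{3/2}\cos^dx),\qquad |A-1|+|\delta|=O(\lambda).$$
*Its local mass function depends on time.*

*The same holds for every pair $(d,p)$ satisfying the explicit condition (ND) of §3.*

We do not verify (ND) for excited modes when $d\ge4$. We make no claim about stability, or about convergence of the series in [11].

**Method.** We use the strategy of Berti and Bolle [1] for the semilinear string. High resonant modes are controlled by the frequency shift, so non-degeneracy matters only on a block whose size is independent of the amplitude. The other modes are treated by Fourier analysis in time and a lower bound on *products* of small divisors.

That argument needs a perturbation of order zero, whereas (1.1) is quasilinear, nonlocal, and singular at both ends. We reduce to order zero by conjugating the return map of radial light rays to a rotation, and by passing to potentials in which the linearised constraints gain a derivative. Changes of variables inside a Nash–Moser scheme are used in the same spirit in [10].

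## 2. Setting

Write $s=\sin x$, $c=\cos x$, $\varrho=sc$, $y=\cos2x$, $k=(d-1)/2\ge1$, and
$$W=k/\varrho,\qquad \nu=\varrho\cot^{2k}x,\qquad w=-\nu'=(2k-y)\cot^{2k}x>0 .$$
Integrals without limits are over $(0,\pi/2)$.

### 2.1 The equations

Put $a=Ae^{-\delta}$, $A=1-\nu m$, $\Pi=\phi_t/a$ and $E=\tan^{2k}x\,(\Pi^2+\phi_x^2)$. The function $m$ is the local mass, and $m(t,\pi/2)$ is the mass. The standard reduction of (1.1) [3, 11] is
$$\Pi_t=\cot^{2k}x\,(\tan^{2k}x\;a\phi_x)_x,\quad m_x=AE,\quad \delta_x=-\nu E,\quad m_t=2aA\tan^{2k}x\;\Pi\phi_x .$$
The two middle equations, with $m(t,0)=0$, give
$$\delta=\int_x^{\pi/2}\nu E,\qquad m=e^{\delta}\int_0^xe^{-\delta}E,\qquad a=1-\int_x^{\pi/2}we^{-\delta}m.\tag{2.1}$$
A variation $\dot E$ of $E$ produces
$$e^{-\delta}\dot m=\int_0^xa\dot E,\qquad \dot a=-\nu\int_0^xa\dot E-a\int_x^{\pi/2}\nu\dot E.\tag{2.2}$$

Define the formally skew-adjoint operator
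$$\mathcal A=S\partial_x+WJ,\qquad S=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
It suffices to solve $\psi_t=a\mathcal A\psi$ for an $\mathbb R^2$-valued $\psi$, where $a$ is given by (2.1) with $E=|\mathcal A\psi|^2$.

Indeed, set $\phi=\cot^kx\,\psi_1$. Then $u=\mathcal A\psi=\tan^kx\,(\Pi,\phi_x)$, and $u_t=\mathcal A(au)$ gives the equation for $\Pi$. Also $aE_t=(2a^2u_1u_2)_x$, so (2.2) gives the equation for $m_t$.

After rescaling time by $\omega$ and $\psi$ by $\sqrt\lambda$, we must find $2\pi$-periodic solutions of
$$F(\lambda,\psi):=b\psi_t-\mathcal A\psi=0,\qquad b=\frac{p(1-\tau\lambda)}{a},\qquad E=\lambda|\mathcal A\psi|^2.\tag{2.3}$$

All vector functions below satisfy $\psi(t+\pi)=-\psi(t)$. We call $\psi$ *even* if $\psi_1$ is even and $\psi_2$ is odd in $t$, and *odd* in the opposite case. We seek an even $\psi$. Then $b$ is even and $\pi$-periodic in $t$, and $F$ is odd.

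### 2.2 Modes

For $q=d+2n$, let $g_q$ and $f_q$ be the $L^2$-normalised positive multiples of
$$s^kc^{k+1}P_n^{(k-1/2,\,k+1/2)}(y)\qquad\text{and}\qquad s^{k+1}c^kP_n^{(k+1/2,\,k-1/2)}(y).$$
Each family is an orthonormal basis, and $e_q=\cot^kx\,g_q$. Standard identities for Jacobi polynomials give
$$g_q'=Wg_q-qf_q,\qquad f_q'=qg_q-Wf_q,\qquad f_q(x)=(-1)^ng_q(\tfrac\pi2-x).\tag{2.4}$$
By [13, Theorems 7.32.2 and 8.21.13],
$$|g_q|+|f_q|\lesssim1,\qquad g_q+if_q=\tfrac2{\sqrt\pi}e^{i(qx-k\pi/2)}+O\big(1/(q\varrho)\big).\tag{2.5}$$

For odd $l\in\mathbb Z$ and $q\in\Sigma$, put
$$\mathbf e_{lq}=(g_q\cos lt,\,-f_q\sin lt),\qquad \mathbf e'_{lq}=-(g_q\sin lt,\,f_q\cos lt).$$
These are orthonormal bases of the even and odd functions in $L^2(dt\,dx/2\pi)$, and
$$\partial_t\mathbf e=l\mathbf e',\quad \partial_t\mathbf e'=-l\mathbf e,\quad \mathcal A\mathbf e=q\mathbf e',\quad \mathcal A\mathbf e'=-q\mathbf e .$$

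### 2.3 Function spaces

Let $\sigma=\log\tan x$, so that $\partial_\sigma=\varrho\partial_x$. Let $C^n$ be the space of functions with $n$ bounded continuous derivatives in $(t,\sigma)\in\mathbb T\times\mathbb R$, with norm $|\cdot|_n$. Let $\mathcal Y^n$ consist of the functions $u=\varrho^k(c\tilde u_1,s\tilde u_2)$ with $\tilde u\in C^n$. Its norm, also written $|u|_n$, is the $C^n$ norm of $\tilde u$. The superscript $\infty$ denotes the intersection over all $n$.

A sup-norm bound for $\int_0^x$ or $\int_x^{\pi/2}$, with powers of $s$ and $c$ as weights, implies the same bound in $C^n$. This is because $\partial_\sigma$ of the integral is $\pm\varrho$ times the integrand. We use this repeatedly.

For example, $\psi=\mathcal A^{-1}u$ is given by
$$\tilde\psi_1=-c^{-2k-1}\int_x^{\pi/2}c^{2k}s\,\tilde u_2,\qquad \tilde\psi_2=s^{-2k-1}\int_0^xs^{2k}c\,\tilde u_1,\tag{2.6}$$
so $\mathcal A^{-1}$ is bounded on $\mathcal Y^n$. By (2.1), $a$ and $a_x/\varrho$ are smooth $C^n$-valued functions of $(\lambda,u)\in\mathbb R\times\mathcal Y^n$.

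Our unknown is $v=\mathcal A^2\psi$, and we always write $u=\mathcal A\psi$. For small $\lambda$, the map
$$\mathcal F(\lambda,v):=\mathcal AF=bu_t+b_xS\psi_t-v$$
is smooth from bounded sets of even functions in $\mathcal Y^{n+1}$ to even functions in $\mathcal Y^n$. Its zeros solve (2.3).

## 3. The resonant equation

Define $m^\pm_{pq}=\int_0^x(g_pg_q\mp f_pf_q)$ and $m_q=\frac12m^-_{qq}$. By (2.4),
$$m^+_{pq}=\frac{g_pf_q+f_pg_q}{q+p},\qquad m^-_{pq}=\frac{g_pf_q-f_pg_q}{q-p}\quad(q\ne p\text{ in the latter}).\tag{3.1}$$
Set
$$\tau=\int w\big(m_p^2+\tfrac18(m^+_{pp})^2\big),\qquad 
\beta_q=\int w\big(m_pm_q+\tfrac14(m^+_{pq})^2+\tfrac14(m^-_{pq})^2\big)-\tau .$$
By (2.5), $\beta_q\to\beta_\infty:=\frac2\pi\int xwm_p-\tau$ as $q\to\infty$. Until §7 we assume
$$\beta_\infty\ne0\quad\text{and}\quad\beta_{lp}\neq0\ \text{ for }l=3,5,7,\dots\tag{ND}$$

The first identity below is a form of the selection rule of [7].

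**Lemma 1.** *Let $q_1,q_2,q\in\Sigma$ and $2j=q_1+q_2$. Then*
$$\int w\,m^+_{q_1q_2}\,m^-_{q,q+2j}=0,\qquad \int w\,m^+_{q_1q_2}\sin2jx=0 .$$

*Proof.* By (2.4) and (3.1), $m^+_{q_1q_2}/\varrho^d$ is a polynomial in $y$ of degree $j-d$, with the parity of $j-d$. Also, $w\varrho^d$ is a constant multiple of $\sin2x\,(1+y)^{d-1}(d-1-y)$, and this polynomial in $y$ has no $y^{d-1}$ term. Hence $wm^+_{q_1q_2}$ is a combination of the functions $y^i\sin 2x$ with $i=j$ or $i\le j-2$.

Both $m^-_{q,q+2j}$ and $\sin2jx$ have parity $(-1)^{j+1}$ under $x\mapsto\frac\pi2-x$. This disposes of $i=j$.

For $i\le j-2$, counting degrees shows that $y^i\sin2x\,f_q\perp g_{q+2j}$, that $y^i\sin2x\,g_q\perp f_{q+2j}$, and that $y^i\sin 2x\perp\sin2jx$. ∎

Expand $F=L_0\psi+\lambda F_1(\psi)+O(\lambda^2)$, where
$$L_0=p\partial_t-\mathcal A,\qquad F_1=p(V-\tau)\psi_t,\qquad V=\int_x^{\pi/2}w\mathsf m,\qquad \mathsf m=\int_0^x|u|^2.$$
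Let $P_0$ be the orthogonal projection onto $\ker L_0$, which is spanned by the modes with $q=lp$. Put $\psi^0=\mathbf e_{1p}/p$, $v^0=\mathcal A^2\psi^0$ and $L_1=F_1'(\psi^0)$.

**Lemma 2.** *We have $P_0F_1(\psi^0)=0$ and $P_0L_1\mathbf e_{l,lp}=lp\,\hat\beta_l\,\mathbf e'_{l,lp}$, where $\hat\beta_1=2\tau$ and $\hat\beta_l=\beta_{lp}$ for $l\ge3$.*

*Proof.* Let $\psi=\sum z_l\mathbf e_{l,lp}/(lp)$, so that $p\psi_t=u=\sum z_l\mathbf e'_{l,lp}$. Then $\langle F_1(\psi),\mathbf e'_{l,lp}\rangle=\frac14\partial_{z_l}(Q-2\tau|z|^2)$, where $Q$ is the time average of $\int w\mathsf m^2$ and
$$\mathsf m=\tfrac12\sum_{l,l'} z_lz_{l'}\big(m^-_{lp,l'p}\cos(l-l')t-m^+_{lp,l'p}\cos(l+l')t\big).\tag{3.2}$$
Expand $Q$ in $z'=(z_3,z_5,\dots)$. The coefficients of $z_1^3z_3$ and of $z_1^2z_lz_{l+2}$ vanish by Lemma 1. What remains is
$$Q=\tau z_1^4+2z_1^2\sum_{l\ge3}(\tau+\beta_{lp})z_l^2+(\text{degree}\ge3\text{ in }z').$$
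Differentiate at $z_1=1$, $z'=0$. ∎

By (ND), $\inf_l|\hat\beta_l|>0$.

## 4. Conformal coordinates

Let $\lambda_0$ be small, $I=[\lambda_0/2,4\lambda_0]$ and $\Lambda\ge1/\lambda_0$. Fix an integer $n_0$ and a sequence $(K_n)$. We call $(\lambda,v)$ *admissible* if $\lambda\in I$, $v$ is even, and
$$|v-v^0|_n\le K_n\lambda\Lambda^{(n-n_0)_+}\quad\text{for all }n.$$
Constants may depend on $d,p,(K_n)$, but never on $\lambda_0$, $\Lambda$ or the admissible pair.

A function belongs to $\mathcal O(\epsilon)$ if its $C^n$ norm is at most $C_n\epsilon\Lambda^{(n-n_0+\kappa)_+}$ for all $n$. Here $\kappa$ counts the derivatives lost so far. It increases finitely many times, by amounts independent of $n_0$, and we fix $n_0\ge\kappa+10$ at the end.

The function $n\mapsto(n-n_1)_+$ is superadditive. Hence, by the Leibniz and Faà di Bruno formulas and Gronwall's lemma, these classes are stable under:

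- products and smooth functions;
- composition with, and inversion of, maps $\mathrm{id}+\mathcal O(\lambda)$;
- integration along the curves $dt/dx=\pm b$.

If $V^0$ is the value of $V$ at $\psi^0$, then (2.1) gives
$$b=p+\lambda p(V^0-\tau)+\mathcal O(\lambda^2),\qquad b_x\in\varrho\,\mathcal O(\lambda).\tag{4.1}$$

### 4.1 The return map

A light ray $dt/dx=\pm b$ that leaves $x=0$ at time $t$ is reflected at $\pi/2$ and returns at a time $\mathsf r(t)$. The map $\mathsf r$ lifts a diffeomorphism of $\mathbb R/\pi\mathbb Z$. Define $\alpha$ by $\pi\alpha=\lim\mathsf r^j(t)/j$.

By (3.2), $V^0=\int_x^{\pi/2}w\,(m_p-\frac12m^+_{pp}\cos2t)$. Integrate (4.1) along the ray. At order $\lambda$, the oscillating part of $V^0$ contributes a multiple of $\cos 2t\int wm^+_{pp}\sin2px$, which vanishes by Lemma 1. Thus
$$\mathsf r(t)=t+\pi p(1+\beta_\infty\lambda)+\mathcal O(\lambda^2),\qquad \alpha=p(1+\beta_\infty\lambda)+O(\lambda^2).\tag{4.2}$$

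Our first non-resonance condition is
$$|l\alpha-j|\ge\tfrac14|\beta_\infty|\lambda_0\,l^{-3/2}\qquad(l\ge1,\ j\in\mathbb Z).\tag{D}$$
The rest of §4 and §5 prove the following.

**Proposition 3.** *There are $n_0$ and $\kappa_1$, independent of $(K_n)$, such that the following holds for small $\lambda_0$. To each admissible pair satisfying (D) one can attach a real number $U_0=O(\lambda)$ so that, for any two such pairs,*
$$|U_0-\hat U_0|\lesssim\lambda_0^{-1}\big(|\lambda-\hat\lambda|+|v-\hat v|_{n_0}\big).\tag{4.3}$$
*Suppose in addition that*
$$|q^2-\alpha^2l^2+U_0|\ge l^{-1/8}\qquad(l\ge1\text{ odd},\ q\in\Sigma,\ q\ne lp).\tag{M}$$
*Then $\mathcal F'=\partial_v\mathcal F(\lambda,v)$ is a bijection of the even part of $\mathcal Y^\infty$. If $|f|_n\lesssim_n\Lambda^n$ for all $n$, then $|\mathcal F'^{-1}f|_n\lesssim_n\Lambda^{n+\kappa_1}$ for all $n$.*

**Lemma 4.** *Under (D) there is an odd map $\varphi=\mathrm{id}+\mathcal O(\lambda)$, with $\varphi-\mathrm{id}$ $\pi$-periodic, such that $\mathsf r\circ\varphi=\varphi(\cdot+\pi\alpha)$. For two such pairs, $|\varphi-\hat\varphi|_{n_0-\kappa}$ satisfies the bound in (4.3).*

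*Proof.* We use Herman's Schwarzian derivative method [9]. A map $\varphi$ with $\varphi(0)=0$ is determined by the mean-zero function $\eta=\varphi''/\varphi'$, and $\operatorname{Sch}\varphi=\eta'-\eta^2/2$.

Let $\Gamma$ remove the mean and then invert $g\mapsto g(\cdot+\pi\alpha)-g$. By (D), $\Gamma:H^{r+3/2}\to H^r$ has norm $O(1/\lambda)$. By (4.2), $\operatorname{Sch}\mathsf r\in\mathcal O(\lambda^2)$. Therefore
$$\eta'=\tfrac12(\eta^2-\operatorname{mean}\eta^2)+\Gamma\big[(\operatorname{Sch}\mathsf r)\circ\varphi\cdot\varphi'^2\big]$$
can be solved by contraction in a ball of radius $O(\lambda)$ in $H^1$. The tame product and composition estimates give
$$\|\eta\|_{H^{r+1/2}}\lesssim_r\|\eta\|_{H^r}+\lambda^{-1}|\operatorname{Sch}\mathsf r|_{\lceil r\rceil+1}\qquad(r\ge1).$$
By induction, $\eta\in\mathcal O(\lambda)$.

By the chain rule for the Schwarzian, $\varphi_1=\mathsf r\circ\varphi$ and $\varphi_2=\varphi(\cdot+\pi\alpha)$ have Schwarzians differing by a constant $C$. With $\eta_i=\varphi_i''/\varphi_i'$, this reads
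$$\big((\eta_1-\eta_2)/\sqrt{\varphi_1'\varphi_2'}\big)'=C/\sqrt{\varphi_1'\varphi_2'}.$$
Periodicity forces $C=0$. Since $\eta_1-\eta_2$ has mean zero, it vanishes. So $\varphi_1-\varphi_2$ is constant. The constant is zero because $\varphi^{-1}\mathsf r\varphi$ has rotation number $\pi\alpha$.

Since $b$ is even, $\mathsf r(-\mathsf r(t))=-t$. Thus $-\varphi(-t)$ is also a conjugacy fixing $0$. As $\alpha$ is irrational, it equals $\varphi$.

For any other admissible pair,
$$\varphi^{-1}\hat{\mathsf r}\varphi(t)=t+\pi\alpha+(1+O(\lambda))\,(\hat{\mathsf r}-\mathsf r)(\varphi(t)),\tag{4.4}$$
so $|\hat\alpha-\alpha|\lesssim|\hat{\mathsf r}-\mathsf r|_0$.

If both pairs satisfy (D), subtract the two identities $\operatorname{Sch}\varphi(\cdot+\pi\alpha)-\operatorname{Sch}\varphi=(\operatorname{Sch}\mathsf r)\circ\varphi\cdot\varphi'^2$ and apply $\Gamma$. For $1\le n\le n_0-\kappa$ this gives
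$$\|\eta-\hat\eta\|_{H^n}\lesssim\lambda\|\eta-\hat\eta\|_{H^n}+\lambda^{-1}|\mathsf r-\hat{\mathsf r}|_{n+4}.$$
Absorb the first term. ∎

### 4.2 The local part of the linearised operator

Solve $\partial_x\xi_\pm=\pm b\,\partial_t\xi_\pm$ with $\xi_\pm(t,0)=\varphi^{-1}(t)$. Then $\xi_\pm=t\pm px+\mathcal O(\lambda)$. By Lemma 4, $\xi_+-\xi_-=\pi\alpha$ at $x=\pi/2$. Put
$$T=\frac{\xi_++\xi_-}2,\qquad X=\frac{\xi_+-\xi_-}{2\alpha},\qquad\text{so that}\quad T_x=\alpha bX_t,\quad \alpha X_x=bT_t .$$

The function $\chi=X-x$ vanishes at both ends, and $\chi_x\in\mathcal O(\lambda)$. Using (4.1), we find successively that $\chi$, $T_x$ and $\chi_{xx}$ lie in $\varrho\,\mathcal O(\lambda)$. In particular $(t,\sigma)\mapsto(T,\log\tan X)$ is a diffeomorphism of the form $\mathrm{id}+\mathcal O(\lambda)$. It respects our symmetries, since $T$ is odd, $X$ is even, and $T-t$ and $X$ are $\pi$-periodic in $t$.

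Let $\mathcal A_X$ be $\mathcal A$ in the variable $X$, and set
$$\mathcal D=\alpha\partial_T-\mathcal A_X,\qquad \tilde{\mathcal D}=\alpha\partial_T+\mathcal A_X,\qquad \Omega=X_x-bX_tS .$$
The chain rule gives $b\partial_t-S\partial_x=\Omega(\alpha\partial_T-S\partial_X)$. Hence $\Omega^{-1}(b\partial_t-\mathcal A)=\mathcal D+Z$, where
$$Z=z_1J+z_2SJ,\qquad z_1=W(X)-\frac{W(x)X_x}{\det\Omega},\qquad z_2=-\frac{kb\,(\chi/\varrho)_t}{\det\Omega}.$$

The function $\varrho\chi_x-\varrho'\chi$ vanishes at both ends, and its $x$-derivative is $\varrho(\chi_{xx}+4\chi)$. It therefore lies in $\varrho^3\mathcal O(\lambda)$. Consequently
$$(\chi/\varrho)_x\in\varrho\,\mathcal O(\lambda),\qquad \varrho(X)=\varrho X_x+\varrho^3\mathcal O(\lambda).$$
Also $\det\Omega=X_x^2+\varrho^2\mathcal O(\lambda)$. It follows that $Z$, $Z_T$, $Z_X$ and $z_1/\varrho$ lie in $\mathcal O(\lambda)$. Since $\mathcal A_XZ+Z\mathcal A_X=SZ_X-2W(X)z_1$,
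$$\tilde{\mathcal D}Z-Z\mathcal D\ \text{ and }\ Z\tilde{\mathcal D}-\mathcal DZ\ \text{ are multiplications by matrices in }\mathcal O(\lambda).\tag{4.5}$$

### 4.3 The nonlocal part

Insert $\dot E=2\lambda u\cdot\mathcal Ah$ in (2.2) and integrate by parts. The boundary terms at $x$ cancel. Thus $L=\partial_\psi F$ is
$$Lh=bh_t-\mathcal Ah+\dot b[h]\psi_t,\qquad 
\dot b[h]=-\frac{2\lambda b}{a}\Big(\nu\int_0^x\mathcal A(au)\cdot h+a\int_x^{\pi/2}\mathcal A(\nu u)\cdot h\Big).\tag{4.6}$$
Write
$$\mathcal L=\Omega^{-1}L=\mathcal D+B,\qquad B=Z+N,\qquad Nh=\dot b[h]\,\Omega^{-1}\psi_t.$$
The operator $B$ exchanges even and odd functions.

From now on $H^n$ denotes the space with norm
$$\|h\|_n=\sum_{i+j\le n}\Lambda^{-i-j}\|\partial_t^i\partial_\sigma^jh\|_{L^2(dt\,dx)}.$$
The same definition in the variables $(T,X)$ gives a uniformly equivalent norm.

A *Hardy operator* is an operator $h\mapsto\int K(t,x,x')h(t,x')\,dx'$ such that $\max(x,x')K\in\mathcal O(1)$, in the variables $(t,\sigma,\sigma')$, on each closed side of the diagonal. Let $\mathcal B$ be the class of sums of a Hardy operator and a multiplication by a matrix in $\mathcal O(1)$.

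Hardy's inequality shows that a Hardy operator $K$ is bounded on $L^2$. Moreover $\partial_\sigma K$ and $K\partial_\sigma$ lie in $\mathcal B$, the multiplication part coming from the jump across the diagonal. Hence operators in $\mathcal B$ are bounded on every $H^n$.

We have $\psi_t,\mathcal A(au)\in\varrho^k\mathcal O(1)$ and $\mathcal A(\nu u)\in\nu\varrho^{k-1}\mathcal O(1)$. So the kernel of $N$ is $\mathcal O(\lambda)$ times
$$s^{1-k}c^{3k+1}(s'c')^k\quad(x'<x),\qquad (sc)^ks'^{-k}c'^{3k}\quad(x'>x),$$
where $s'=\sin x'$ and $c'=\cos x'$. Since $k\ge1$, both $\varrho^{-1}N$ and $N\varrho^{-1}$ are $\lambda$ times Hardy operators.

Call an operator *radial* if it has the form $\varrho^{-1}(\theta_1\partial_\sigma+\theta_2)$ with matrices $\theta_i\in\mathcal O(1)$. The product of $N$ with a radial operator, in either order, then lies in $\lambda\mathcal B$.

Modulo radial operators, $\mathcal D=(p+\mathcal O(\lambda))\partial_t$, while $\partial_T$ and $\tilde{\mathcal D}$ lie in $\mathcal O(1)\partial_t$. Thus $\partial_t\in\mathcal O(1)\mathcal D$ modulo radial operators. Also $[\partial_t,N]\in\lambda\mathcal B$. Together with (4.5), this proves
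$$\tilde{\mathcal D}B=B_1\mathcal D+B_2,\qquad [\partial_T,B]=B_1'\mathcal D+B_2',\qquad B_i,B_i'\in\lambda\mathcal B.\tag{4.7}$$

We regard $\mathcal D$ and $\tilde{\mathcal D}$ as skew-adjoint operators, defined through the bases of §2.2. The basis functions are $O(\varrho)$, so cutting them off near the ends shows that $C_c^\infty$ is a core. Our identities therefore extend from $C_c^\infty$ to the domains.

Finally, write
$$B_3:=B_2-B_1B=U+\lambda K-B_1N,\tag{4.8}$$
where $U\in\mathcal O(\lambda)$ is a matrix and $K$ is a Hardy operator. Define $U_0$ as the $T$-average of $\frac1\pi\int\operatorname{tr}U\,dX$.

The matrix $U$ is obtained from $(\lambda,v,\alpha,\varphi)$ by finitely many products, derivatives, weighted integrals, flows and compositions. Each operation is Lipschitz with a fixed loss of derivatives. Hence Lemma 4 gives (4.3).

## 5. Inversion of the linearised operator

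In this section the modes and the scalar product refer to $(T,X)$.

### Step 1. Removing the non-singular modes

Call $(l,q)$ *singular* if $|\alpha l-q|<\frac12$. Then $l>0$ and $l$ determines $q$, so we write $\mathbf e_l,\mathbf e_l'$.

Let $P$ project onto all singular modes, and $P_+$ onto the even ones. Put $G=\mathcal D^{-1}(1-P)$. Both $G$ and $\mathcal DP$ are bounded on $L^2$ and commute with $\partial_T$. We identify the range of $P_+$ with a space of sequences, and set $\mu=1+l/\Lambda$.

Solving the expression for $\mathcal Dh$ for $\varrho\,\partial_Xh$ gives
$$\|h\|_{n+1}\lesssim_n\|h\|_n+\Lambda^{-1}\|h_T\|_n+\|\mathcal Dh\|_n.\tag{5.1}$$
By induction, $\|\zeta\|_n\asymp_n\|\mu^n\zeta\|$ on the range of $P$, and $P$ and $G$ are bounded on $H^n$.

For small $\lambda_0$, a Neumann series inverts $1+BG$ on $H^0$ and $H^1$. The inverse is then bounded on every $H^n$, with no further smallness. To see this, assume it for some $n\ge1$ and let $g+BGg=f\in H^{n+1}$. Then
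$$(1+BG)g_T=f_T-[\partial_T,B]Gg,$$
and the right side is controlled in $H^n$ by (4.7). This controls $g_T$ in $H^n$. By (5.1) it controls $Gg$, and hence $g=f-BGg$, in $H^{n+1}$.

Consequently $\mathcal E=(1+GB)^{-1}=1-G(1+BG)^{-1}B$ is bounded on every $H^n$. For even $h$, the equation $\mathcal Lh=f$ is equivalent to
$$h=\mathcal E(\zeta+Gf),\qquad \mathcal S\zeta:=\mathcal D\zeta+PB\mathcal E\zeta=P(f-B\mathcal EGf),\tag{5.2}$$
where $\zeta=P_+h$.

Since $\mathcal D\mathcal E\zeta=\mathcal S\zeta-B\mathcal E\zeta$, (4.7) yields
$$\mathcal H:=(\tilde{\mathcal D}-P_+B_1)\mathcal S=\operatorname{diag}(q^2-\alpha^2l^2)+P_+B_3\mathcal E.\tag{5.3}$$
The factor $\tilde{\mathcal D}-P_+B_1$ is injective on odd singular modes, because $\alpha l+q\ge1$ and $B_1$ is small. It remains to invert $\mathcal H$.

### Step 2. The form of $\mathcal H$

We first show that, for a Hardy operator $K$ and $\zeta=P_+\zeta$,
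$$\|K\zeta\|\lesssim\|l^{-1/4}\zeta\|.\tag{5.4}$$
Suppose that $\zeta$ is supported in $\ell\le l<2\ell$. Let $\theta$ be a smooth function of $\varrho/\epsilon$ which vanishes for $\varrho\le\epsilon$ and equals $1$ for $\varrho\ge2\epsilon$. There is only one $q$ for each $l$, so (2.5) gives $\|(1-\theta)\zeta\|\lesssim\epsilon^{1/2}\|\zeta\|$.

Write $\zeta=\partial_T\zeta'$, so that $\|\zeta'\|+\|\mathcal D\zeta'\|\lesssim\|\zeta\|/\ell$. Now $\partial_T\in\mathcal O(1)\mathcal D$ modulo radial operators, and $K\theta$ times a radial operator lies in $\epsilon^{-1}\mathcal B$. Hence $\|K\theta\zeta\|\lesssim(\epsilon\ell)^{-1}\|\zeta\|$. Taking $\epsilon=\ell^{-2/3}$ and summing over dyadic $\ell$ proves (5.4).

By (4.5), $GZ\zeta=\big((1-P)Z+G\,\mathcal O(\lambda)\big)\tilde{\mathcal D}^{-1}\zeta$. Combining this with (5.4) for $N$, we get
$$\|\mathcal E\zeta-\zeta\|=\|\mathcal EGB\zeta\|\lesssim\lambda\|l^{-1/4}\zeta\|.$$

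By (2.5) and the bound $|U_X|\lesssim\lambda/\varrho$, we have $\langle U\mathbf e_l,\mathbf e_l\rangle=U_0+O(\lambda l^{-1}\log 2l)$. Let $U^o$ be the off-diagonal part of $P_+UP_+$. Integration by parts in $T$ gives
$$|U^o_{ll'}|\lesssim_n\lambda|l-l'|^{-3}(1+|l-l'|/\Lambda)^{-n}.\tag{5.5}$$

By (4.8) and (5.3), we conclude that
$$\mathcal H=\operatorname{diag}(q^2-\alpha^2l^2+U_0)+U^o+R,$$
where $\|R\,l^{1/4}\|\lesssim\lambda$ and $\|\mu^nR\mu^{-n}\|\lesssim_n\lambda$ for all $n$. Interpolating between these two bounds gives
$$\|\mu^nR\,\mu^{-n}l^{3/16}\|\lesssim_n\lambda\qquad\text{for all real }n\ge0.\tag{5.6}$$

### Step 3. Products of small divisors

Put $D_l=q^2-\alpha^2l^2+U_0$ if $q\neq lp$, and $D_l=(p^2-\alpha^2)l^2$ if $q=lp$. By (M) and (4.2), $|D_l|\gtrsim\lambda l^{-1/8}$ in both cases. As in [1], products obey a better bound:
$$|D_lD_{l'}|\,|l-l'|^2\gtrsim\lambda^2\max(l,l')^{7/8}\qquad(l\ne l').\tag{5.7}$$

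To prove it, let $j=l'-l>0$ and fix a small constant $\epsilon$. If $j\ge\epsilon l'^{2/3}$, the individual bounds suffice. Otherwise, (D) shows that one of $|\alpha l-q|$ and $|\alpha l'-q'|$ is $\gtrsim\lambda j^{-3/2}$. Since $U_0=O(\lambda)$ and $\epsilon$ is small, the corresponding $|D|$ is $\gtrsim\lambda l'j^{-3/2}$. This proves (5.7).

Let $\mathsf a_l=|D_l|^{1/2}l^{1/16}\gtrsim\lambda^{1/2}$ and $\mathsf b_l=\mathsf a_ll^{-1/8}$. Write
$$\mathcal T=\mathsf a^{-1}\mathcal H\,\mathsf b^{-1}=\operatorname{sgn}D+\mathcal T_1 .$$
Then
$$\|\mu^n\mathcal T_1\mu^{-n}l^{1/16}\|\lesssim_n1\qquad(n\ge0).\tag{5.8}$$
Indeed, the contribution of $R$ is bounded by (5.6). The contribution of $U^o$ has entries $\lesssim_n|l-l'|^{-2}$, by (5.5) and (5.7). The remaining diagonal term $U_0/|D_l|$, present when $q=lp$, is $O(l^{-2})$.

### Step 4. The finite resonant block

Fix $l_*$. For small $\lambda_0$, each odd $l$ with $0<l\le l_*$ is singular, with $q=lp$. For such $l,l'$ we have $\mathcal S\mathbf e_{l'}=P\mathcal L\mathbf e_{l'}+O(\lambda^2)=O(\lambda)$.

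Changing variables back to $(t,x)$,
$$\langle\mathcal L\mathbf e_{l'},\mathbf e_l'\rangle_{T,X}=\langle L(\mathbf e_{l'}+r),\mathbf e'_l+r'\rangle_{t,x},\qquad r,r'\in\varrho\,\mathcal O(\lambda).$$
Now $L=L_0+\lambda L_1+O(\lambda^2)$, and $L_0$ is skew-adjoint and annihilates both modes. So this entry equals $\lambda\langle L_1\mathbf e_{l'},\mathbf e'_l\rangle+O(\lambda^2)$.

By Lemma 2, (4.2) and (5.3), the block $l,l'\le l_*$ of $\mathcal T$ equals
$$-\operatorname{diag}(\hat\beta_l/|\beta_\infty|)+O_{l_*}(\lambda).$$

The operator $\operatorname{sgn}D+\mathcal T_1\mathbf 1_{l\le l_*}$ is block triangular. By (ND) and (5.8), its inverse has a bound independent of $l_*$ once $\lambda_0$ is small. It differs from $\mathcal T$ by $O(l_*^{-1/16})$. Choosing first $l_*$ and then $\lambda_0$, we obtain $\|\mathcal T^{-1}\|\lesssim1$.

If $\mathcal T\xi=g$, then (5.8) gives $\|\mu^n\xi\|\le\|\mu^ng\|+C_n\|\mu^{n-1/16}\xi\|$. By induction, $\|\mu^n\mathcal T^{-1}\mu^{-n}\|\lesssim_n1$.

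Returning to (5.2), for each odd $f\in H^\infty$ there is a unique even $h\in H^\infty$ with $Lh=f$, and
$$\|h\|_n\lesssim_n\Lambda^3\|f\|_{n+2}.$$

### Step 5. Recovering the weights

Suppose that $f,\mathcal Af\in\mathcal Y^\infty$. Sobolev embedding on the cylinder gives $h\in\varrho^{-1/2}C^\infty$. The null solutions $(\tan^kx,0)$ and $(0,\cot^kx)$ of $\mathcal A$ are not in this space. Therefore
$$h=\mathcal A^{-1}\big(bh_t+\dot b[h]\psi_t-f\big).$$

By (2.6), $\mathcal A^{-1}$ maps $\varrho^rC^n$ to $\varrho^{r+1/2}C^n$ for $-\frac12\le r\le k-\frac12$, and maps $\varrho^kC^n$ to $\mathcal Y^n$. By the kernel bounds in §4.3, $h\mapsto\dot b[h]\psi_t$ preserves each of these spaces $\varrho^rC^n$. After finitely many iterations, $h\in\mathcal Y^\infty$.

Then (4.6) gives $\dot b[h]\in C^\infty$, and so $\mathcal Ah\in\mathcal Y^\infty$. By §2.3 this gives $\partial_x\dot b[h]\in\varrho C^\infty$. Applying $\mathcal A$ to the equation now shows that $\mathcal A^2h\in\mathcal Y^\infty$.

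The number of derivatives used depends only on $d$, and each costs one factor $\Lambda$. Since $\mathcal F'=\mathcal AL\mathcal A^{-2}$, Proposition 3 follows. ∎

## 6. Proof of the theorem under (ND)

### 6.1 Approximate solutions

There are polynomials $\psi(\lambda)=\psi^0+O(\lambda)$, with even coefficients in $\mathcal A^{-2}\mathcal Y^\infty$, that solve (2.3) to any prescribed order.

Indeed, suppose that $F(\lambda,\psi)=\lambda^jf+O(\lambda^{j+1})$. By Lemma 2, choose $h\in\ker L_0$ with $P_0(f+L_1h)=0$; for $j=1$ this gives $h=0$. Then solve $L_0h'=-f-L_1h$. Steps 1 and 5, with $\lambda=0$, $\alpha=p$ and $\Lambda=1$, show that $h,h'\in\mathcal A^{-2}\mathcal Y^\infty$. The function $\psi+\lambda^{j-1}h+\lambda^jh'$ has error $O(\lambda^{j+1})$.

### 6.2 The iteration

For functions of $\lambda$, let $[\cdot]_n$ be the supremum plus the Lipschitz constant, both measured in $|\cdot|_n$. Put $\kappa_2=2\kappa_1+1$, $M=20(n_0+\kappa_2+17)$ and $\Lambda_i=\lambda_0^{-(3/2)^i}$. By §6.1, choose a polynomial $v_0(\lambda)$ with $[\mathcal F(\lambda,v_0)]_0\le\Lambda_0^{-M}$ on $I$ for all small $\lambda_0$.

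Let $\mathsf S_i$ be a smooth even Fourier cutoff at frequency $\Lambda_i$ in $(t,\sigma)$, acting on $\tilde v$. Set $\mathcal C_{-1}=[\lambda_0,2\lambda_0]$. Given $v_i$ on $I$, let $\mathcal C_i$ be the closed set of $\lambda\in\mathcal C_{i-1}$ for which $(\lambda,v_i(\lambda))$ satisfies (D) and (M).

On $\mathcal C_i$ put $h_i=\mathcal F'^{-1}\mathcal F(\lambda,v_i)$. Extend $h_i$ to $I$, affinely on the gaps of $\mathcal C_i$ and by constants beyond its extreme points. This does not increase any $[h_i]_n$. Define
$$v_{i+1}=v_i-\mathsf S_{i+1}h_i .$$

Let $r_i=[\mathcal F(\lambda,v_i)]_0$, taken on $\mathcal C_{i-1}$. We prove inductively that
$$r_i\le\Lambda_i^{-M},\qquad [h_i]_{n_0}\le\Lambda_i^{-17}.\tag{6.1}$$

The earlier bounds give $[v_i-v_0]_n\lesssim_n\lambda_0\Lambda_i^{(n-n_0)_+}$. So $(\lambda,v_i)$ is admissible with $\Lambda=\Lambda_i$, for a sequence $(K_n)$ that depends only on $v_0$ and the cutoff. Also $[\mathcal F]_n\lesssim_n\Lambda_i^n$. Interpolating between the indices $0$ and $10n$ gives $[\mathcal F]_n\lesssim_nr_i^{0.9}\Lambda_i^n$.

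Apply Proposition 3 to $h_i$, and then to its difference at two parameter values,
$$h_i-\hat h_i=\mathcal F'^{-1}\big(\mathcal F-\hat{\mathcal F}-(\mathcal F'-\hat{\mathcal F}')\hat h_i\big).$$
We obtain
$$[h_i]_n\lesssim_nr_i^{0.9}\Lambda_i^{n+\kappa_2}.\tag{6.2}$$
This gives the second bound in (6.1). By Taylor's formula, for every $n$,
$$r_{i+1}\le C[(1-\mathsf S_{i+1})h_i]_1+C[h_i]_1^2\le C_n\Lambda_i^{-n}+r_i^{1.6}.$$
Taking $n=2M$ closes the induction for small $\lambda_0$.

Since $n$ is arbitrary and $1.6>3/2$, the same inequality shows that $r_i$ decays faster than every power of $\Lambda_i$. By (6.2), $v_i$ converges in every $\mathcal Y^n$. For $\lambda\in\bigcap\mathcal C_i$, the limit $v$ solves $\mathcal F=0$ and satisfies $|v-v^0|_{n_0}\lesssim\lambda$.

### 6.3 The measure estimate

Let $\alpha_i(\lambda)$ be the rotation parameter of $(\lambda,v_i(\lambda))$. It is continuous on $I$. The function $(b-p)/\lambda$ is uniformly Lipschitz in $\lambda$ and $t$. Hence the remainder in the formula (4.2) for $\mathsf r$ has Lipschitz constant $O(\lambda_0)$ in $\lambda$. By (4.4),
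$$|\alpha_i(\hat\lambda)-\alpha_i(\lambda)|\asymp|\hat\lambda-\lambda|\quad\text{for all }\hat\lambda\in I,\text{ if }\alpha_i(\lambda)\text{ satisfies (D)}.\tag{6.3}$$

Put $\epsilon_0=1$ and $\epsilon_i=\Lambda_{i-1}^{-17}$ for $i\ge 1$. For $i\ge1$, (4.4) also gives $|\alpha_i-\alpha_{i-1}|\lesssim\epsilon_i$ on $\mathcal C_{i-1}$.

By (4.2), condition (D) never fails with $j=lp$. Any other failure of (D), and any failure of (M), requires $l\gtrsim1/\lambda_0$. For each such $l$, only $O(\lambda_0l)$ values of $j$ or $q$ are relevant.

*Condition (D).* The excluded values of $\alpha$ form a union of intervals of lengths $O(\lambda_0l^{-5/2})$. The relevant intervals have total length $O(\lambda_0^{5/2})$. Hence every component $\Delta$ of this union that meets $\alpha_i(\mathcal C_{-1})$ has both endpoints in $\alpha_i(I)$. These endpoints satisfy (D).

If $\lambda\in\mathcal C_{i-1}$ and $\alpha_i(\lambda)\in\Delta$, then $\alpha_i(\lambda)$ is within $O(\min(\epsilon_i,|\Delta|))$ of an endpoint. By (6.3), such $\lambda$ form a set of measure $O(\min(\epsilon_i,|\Delta|))$. This bound is subadditive in $|\Delta|$, so we may sum it over the original intervals.

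*Condition (M).* On the set where (D) holds, (6.3) and (4.3) show that $q^2-\alpha_i^2l^2+U_0$ has difference quotients of size $\gtrsim l^2$ in $\lambda$. For $i\ge1$ and $\lambda\in\mathcal C_{i-1}$, it differs by $O(l^2\epsilon_i)$ from its value at the previous step, which satisfied (M). So each pair $(l,q)$ removes measure $O(\min(\epsilon_i,l^{-17/8}))$.

Altogether,
$$|\mathcal C_{i-1}\setminus\mathcal C_i|\lesssim\sum_{l\gtrsim1/\lambda_0}\lambda_0l\,\min(\epsilon_i,l^{-17/8})\lesssim\lambda_0\min(\lambda_0^{1/8},\epsilon_i^{1/17}).$$
The sum over $i$ is $O(\lambda_0^{9/8})$. Let $\mathcal C$ be the union of the sets $\bigcap_i\mathcal C_i$ over small dyadic $\lambda_0$.

### 6.4 Regularity at the ends

Use $c\in[0,1]$ as the radial coordinate. Near the centre it is smoothly equivalent to $x^2$, and near infinity to $x$.

Suppose that all $t$-derivatives of $\tilde u$ are $r$ times continuously differentiable in $c$, where $r=-1$ means bounded. This holds for $r=-1$. The average $f\mapsto s^{-2k-1}\int_0^xs^{2k}f$ preserves this regularity. By (2.1), $a$ gains one derivative.

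Near the centre, (2.6) shows that $\tilde\psi_1$ gains one derivative. Using $\tilde u=b\tilde\psi_t$ and (2.6), so do $\tilde u_1$, $\tilde\psi_2$ and $\tilde u_2$, in that order. Near infinity the same argument applies with the indices exchanged.

Thus $\phi/c^d$, $A$ and $\delta$ are smooth in $(t,c)$, and $A=1$ at both ends. This is the asserted regularity. The expansions follow from $v=v^0+O(\lambda)$. In particular, in the original time variable,
$$m=\lambda\big(m_p-\tfrac12m^+_{pp}\cos2\omega t\big)+O(\lambda^2),$$
which depends on time and equals $\lambda+O(\lambda^2)$ at infinity. The first time harmonic of $\phi$ is nonzero, so the period is minimal. ∎

## 7. Verification of (ND)

### 7.1 Dimension $d=3$, all modes

Here $w=s^{-2}+\cos2x$. With $\gamma_q^2=4/(\pi(q^2-1))$,
$$g_q=\gamma_q(q\sin qx-\tan x\cos qx),\qquad f_q=\gamma_q(\cot x\sin qx-q\cos qx).$$
Substitution gives
$$m_q=\frac2\pi\Big(x-\frac2{q^2-1}\sum_{r=1}^{(q-1)/2}\sin4rx\Big).$$
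For $q>p$, and also for $q=p$ with the upper sign, (3.1) gives
$$\pm m^\pm_{pq}=\gamma_p\gamma_q\Big(2\sum_{r=1}^{(p-1)/2}\sin(q\pm p\mp4r)x-\kappa_\pm\sin(q\pm p)x\Big),\qquad\kappa_\pm=(p-1)\frac{q\mp1}{q\pm p}.$$

We use the identity $\int s^{-2}\sin2ix\,\sin2jx=\pi\min(i,j)$ for positive integers $i,j$. In the products of sines that occur, the part $\cos2x$ of $w$ contributes nothing, by parity about $\pi/4$. Summing,
$$\pi\int w(m^\pm_{pq})^2=\frac8{q^2-1}\Big(\kappa_\pm-\frac{p-3}3\Big).\tag{7.1}$$

Next,
$$\int xs^{-2}\sin2jx=\pi\int_0^1\frac{1-(-z)^j}{(1+z)^2}\,dz.$$
Both sides agree for $j=0,1$ and have second difference $\pi(-1)^j/j$. It follows that $\int wx\sin4rx=\pi(\frac12+\eta_r)$, where
$$\eta_r=\int_0^1z^{2r-2}\,\frac{(1-z)^2(1+4z+z^2)}{8(1+z)^2}\,dz .$$
Put $H_q=8\sum_{r\le(q-1)/2}\eta_r$. Then $H_3=16\log2-\frac{32}3$, and $0<H_q<\frac32\int_0^1\frac{1-z}{1+z}dz<1$. We obtain
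$$\pi\int wm_p\Big(m_q-\frac{2x}\pi\Big)=-\frac{\frac23(p-3)+H_q}{q^2-1}\qquad(q\ge p).\tag{7.2}$$

Formulas (7.1) and (7.2) give, for $q>p$,
$$\pi\beta_\infty=\frac{\frac p2-2-\frac1{2p}+H_p}{p^2-1},\qquad 
\pi(\beta_q-\beta_\infty)=\frac1{q^2-1}\Big(2p+2-H_q+\frac{4p(p^2-1)}{q^2-p^2}\Big).$$

If $p\ge5$, both quantities are positive.

If $p=3$, then $\pi\beta_\infty=2\log2-\frac{17}{12}\in(-0.031,-0.030)$. The second quantity exceeds $7/224>0.031$ for $q=9,15$. It is less than $9/440<0.030$ for $q\ge21$.

So (ND) holds for every $p$.

### 7.2 Dimension $d\ge4$, $p=d$

Let $\mathbb E_q$ denote expectation for the probability measure $m_q'\,dx$. Put $\rho=\frac12(g_q^2+f_q^2)=m_q'$ and $\varsigma=\frac12(g_q^2-f_q^2)$. By (2.4),
$$\rho'=2W\varsigma,\qquad\varsigma'=2W\rho-2qf_qg_q,\qquad(f_qg_q)'=2q\varsigma.$$
Integration by parts gives $(q^2-1)\int\varsigma\cos2x=2k$ and $\int\rho\cos4x=-2k\int\varsigma\cos2x$. Hence
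$$\mathbb E_q\,y^2=\frac12\Big(1-\frac{(d-1)^2}{q^2-1}\Big)\ge\frac49\qquad(q\ge3d).\tag{7.3}$$

Let $\mathrm B$ be the beta function and $\gamma=2/\mathrm B(\frac d2,\frac d2)$. Then $m_d'=\gamma\varrho^{d-1}$ and $m^+_{dd}=2\gamma\varrho^d/d$. Put $R_d=2^d\,\mathrm B(\frac d2,\frac{3d}2)/\mathrm B(\frac d2,\frac d2)$. Integration by parts and beta integrals give
$$\int wm_d^2=\frac{\gamma R_d}{2^dd},\qquad \tau=\frac{\gamma R_d}{2^dd}\Big(1+\frac{d-1}{8d+4}\Big)<\frac\gamma{2^{d+1}d}\cdot\frac94R_d .$$

Since $m_d\ge\gamma s^dc^{d-2}/d$,
$$\int_x^{\pi/2}wm_d=\nu m_d+\frac\gamma{2d}c^{2d}\ge\frac\gamma{2^{d+1}d}(1+y)^{d-1}(3-y).$$
The $\mathbb E_q$-expectation of the left side is $\int wm_dm_q$. It therefore suffices to prove
$$\mathbb E_q\,(1+y)^{d-1}(3-y)\ge\tfrac94R_d\qquad(q\ge3d).\tag{7.4}$$
By (2.4), only the even part in $y$ contributes.

For $d=4$, the even part is $3+6y^2-y^4\ge3+5y^2$. By (7.3), its expectation is at least $\frac{47}9>\frac{36}7=\frac94R_4$.

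For $d\ge5$, use $3-y\ge2$. The even part of $2(1+y)^{d-1}$ is convex and increasing in $y^2$. By Jensen's inequality and (7.3), the left side of (7.4) is at least $(5/3)^{d-1}$. This exceeds $\frac94R_d$ for $d=5,6$, since $R_5=\frac{143}{48}$ and $R_6=\frac{128}{33}$. It then does so for all $d\ge5$, because
$$\frac{R_{d+2}}{R_d}=\frac{3(3d+2)(3d+4)}{4(2d+1)(2d+3)}<2<\Big(\frac53\Big)^2.$$

Thus $\inf_{q\ge3d}\beta_q>0$, and (ND) holds. This completes the proof of the theorem. ∎
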